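\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{times,microtype,amsmath,amssymb,enumitem,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propos}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pos}{\mathbb{P}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\B}{\mathsf{B}}

\begin{document}

\title[Kerov polynomials for Macdonald characters]{Positivity of Kerov polynomials\\ for Macdonald characters}
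\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05E05; Secondary: 05E10, 33D52, 46L54}

\begin{abstract}
Kerov polynomials express the normalized characters of the symmetric groups in
terms of the free cumulants of a Young diagram, and F\'eray proved that their
coefficients are non-negative integers. We prove a two-parameter version of
this theorem for Macdonald polynomials. After its leading term is removed, the
Macdonald character on a cycle is a polynomial with non-negative integer
coefficients in $qt-1$, in $(1-q)(t-1)$ and in the free cumulants of the
$(q,t)$-transition measure. Up to an explicit sign, so are all cumulants of
such characters, which covers every cycle type. Equivalently, we obtain a
positivity property of the operator $\nabla$. Its Jack limit is the positivity
of Kerov polynomials for Jack characters, conjectured by Lassalle.
\end{abstract}

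\maketitle

\section{Introduction}

\subsection{Normalized characters and Kerov polynomials}

Let $J^{(\alpha)}_\lambda$ be the Jack polynomial, written in the power sums
$p_1,p_2,\dots$, and let $z_\pi$ be the order of the centralizer of a
permutation of cycle type $\pi$. The \emph{Jack character} is the function of a
Young diagram $\lambda$ given by
\[
\Ch^{(\alpha)}_\pi(\lambda)=\alpha^{-(|\pi|-\ell(\pi))/2}\,z_\pi\,
[p_\pi]\,J^{(\alpha)}_\lambda(p_1+1,p_2,p_3,\dots).
\]
For $\alpha=1$ it is the normalized irreducible character of the symmetric
group. It is a polynomial in $\gamma=\alpha^{-1/2}-\alpha^{1/2}$ and in the
\emph{free cumulants} $R^{(\alpha)}_2,R^{(\alpha)}_3,\dots$, which describe the
shape of $\lambda$ and are recalled in Section~\ref{sec:jack}; see
\cite{Bia03,Las09,DF16}. This is the \emph{Kerov polynomial}. For example,
\begin{equation}\label{eq:jack-example}
\Ch^{(\alpha)}_2=R^{(\alpha)}_3+\gamma R^{(\alpha)}_2,\qquad
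\Ch^{(\alpha)}_3=R^{(\alpha)}_4+3\gamma R^{(\alpha)}_3+(1+2\gamma^2)R^{(\alpha)}_2 .
\end{equation}

For $\alpha=1$, Kerov conjectured that the coefficients of the polynomial for a
cycle are non-negative integers. F\'eray \cite{Fer09} proved this, together
with a version for several cycles, and Do\l\k{e}ga, F\'eray and \'Sniady
\cite{DFS10} showed that the coefficients count certain maps. Both proofs rest
on the Stanley--F\'eray character formula. Lassalle \cite{Las09} conjectured
that positivity holds for all $\alpha$. The zonal case was treated in
\cite{FS11} and the top-degree part in \cite{Sni19}. Ben Dali and Do\l\k{e}ga
\cite{BD23} proved integrality of the coefficients, as well as a related
positivity conjecture in the multi-rectangular coordinates.

Positivity statements of this kind suggest a structure behind the characters
that is not yet understood. Finding it is the motivation for the bijection of
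Trokowska and \'Sniady \cite{TS22} between Stanley trees and factorizations of a
cycle. In the current paper we show that Kerov positivity is already present
at the level of Macdonald polynomials, and we trace it to three elementary
operations on power series.

\subsection{Macdonald characters}

Let $\Lambda$ be the algebra of symmetric functions over $\Q(q,t)$. We use
plethystic notation, with $\Omega[X]=\sum_{n\ge0}h_n[X]$, and we write
$\N=\{0,1,2,\dots\}$. Put
\[
M=(1-q)(1-t),\qquad \hbar=-M,\qquad u=qt-1 .
\]
Let $\Ht_\lambda[X;q,t]$ be the modified Macdonald polynomial. We define the
\emph{Macdonald character} by
\begin{equation}\label{eq:def-ch}
\Ch_\pi(\lambda)=(-1)^{|\pi|}z_\pi\prod_i(1-q^{-\pi_i})(1-t^{-\pi_i})\cdot
[p_\pi]\,\Ht_\lambda[X+1;q^{-1},t^{-1}].
\end{equation}
Up to normalization and a change of parameters, these are the characters of Ben
Dali and D'Adderio \cite{BDA24}; the same functions occur in the work of
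Garsia, Haiman and Tesler \cite{GHT99}. The parameters are inverted in
\eqref{eq:def-ch} so that the results below have no signs.

Several cycles are handled by the \emph{cumulants} $\kappa_\pi$, defined with an
auxiliary alphabet $S$ by
\begin{equation}\label{eq:cumulants}
\log\sum_\pi \Ch_\pi\frac{p_\pi[S]}{z_\pi}=\sum_{\pi\neq\emptyset}\kappa_\pi\frac{p_\pi[S]}{z_\pi}.
\end{equation}
Thus $\kappa_k=\Ch_k$ and $\kappa_{k,l}=\Ch_{k,l}-\Ch_k\Ch_l$.

\subsection{Free cumulants}
\label{sec:free}

Define the series $w$ and $\varphi$, and the elements $R_j,r_j\in\Lambda$, by
\begin{gather}
\label{eq:w}
w=v\,\Omega[vX]=v\,\varphi(w),\qquad \varphi(w)=1+\sum_{j\geq1}R_jw^j,\\
\label{eq:r}
\varphi(w)=(1+w)\exp\sum_{j\geq 1}\frac{r_j}{j}w^j .
\end{gather}
In other words, $R_1,R_2,\dots$ are the \emph{free cumulants} of the sequence of
moments $h_1,h_2,\dots$. They generate $\Lambda$ freely.

To evaluate them on a Young diagram, write $(i,j)$ for the box in row $i$ and
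column $j$. Let $x$ run over the monomials $q^{1-j}t^{1-i}$ of the addable boxes
of $\lambda$, and $x'$ over the monomials $q^{-j}t^{-i}$ of the removable boxes.
We substitute for $X$ the alphabet
\[
X_\lambda=\sum x-\sum x'=1-(1-q^{-1})(1-t^{-1})\sum_{(i,j)\in\lambda}q^{1-j}t^{1-i}.
\]
Then $w=G_\lambda(1/v)$, where
\[ G_\lambda(z)=\frac{\prod(z-x')}{\prod(z-x)} . \]
For $0<q<1<t$ the zeros and the poles interlace, and $G_\lambda$ is the Cauchy
transform of a probability measure $\mathfrak m_\lambda$, the
\emph{$(q,t)$-transition measure}. The $R_j$ are its free cumulants. The $r_j$
are their multiplicative counterparts: $\exp(-\sum r_jw^j/j)$ is Voiculescu's
$S$-transform of $x^{-1}\mathfrak m_\lambda(dx)$.

\begin{example}\label{ex:first}
We have $\Ch_1=r_1$ and
\begin{align*}
\Ch_2&=r_2+(2u+\hbar)R_2,\\
\Ch_3&=r_3+\big(9u+9u^2+3u^3+(9+15u+6u^2)\hbar+(6+4u)\hbar^2+\hbar^3\big)R_3\\
&\qquad+\big(6u^2+3u^3+(3+12u+6u^2)\hbar+(5+4u)\hbar^2+\hbar^3\big)R_1R_2,\\
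-\kappa_{1,1}&=\hbar R_2,\\
-\kappa_{2,1}&=\hbar(4+2u+\hbar)\big((1+u+\hbar)R_3+(u+\hbar)R_1R_2\big).
\end{align*}
\end{example}

Our main result, Theorem~\ref{thm:main}, says that this positivity always
holds. We are not aware of an earlier result of this type for Macdonald
polynomials.

\subsection{The method and related work}

Macdonald characters are values of $\nabla$ on products of power sums. We
extend $\nabla$ to the space $\Lambda[y]$, and obtain formulas for the
characters in terms of two operators $\Y$ and $\Z$ on this space. These formulas
contain many signs. We then transpose them, and pass from the variable $v$ to
the variable $w$ of \eqref{eq:w}. The transposed operators are assembled from a
dilation, a $(q,t)$-derivative and a divided difference, and each of the three
is positive in the variable $w$.

The first step is in substance known. The space $\Lambda[y]$ is the first level
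of the representation of Carlsson and Mellit \cite{CM18}. The operator $\Z$ is
akin to the Lax operator of Nazarov and Sklyanin \cite{NS19}, whose
eigenvectors in the Jack case were studied by Mickler and Moll \cite{MM23}.
Formula \eqref{eq:h} is a form of a theorem of Negu\c t \cite{Neg14}, and the
commutator \eqref{eq:commutator} can be found in \cite{BHMPS23}. We give short
proofs of all that we need from this circle of ideas. The change of variable is
the one that Biane \cite{Bia06} applied to the Frobenius formula. The new part
is the positivity argument of Sections~\ref{sec:dual} and~\ref{sec:expectation}.

\subsection{Outlook}

The proof is algebraic. It would be interesting to know which maps are counted
by the coefficients in Example~\ref{ex:first}. We also do not address the
refinements of Kerov positivity at $\alpha=1$ that were proposed in
\cite{GR07,Las08}.

\subsection{Overview of the paper}

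The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:nabla} we
extend $\nabla$ to $\Lambda[y]$. In Section~\ref{sec:dual} we transpose the
operators and find a cone that they preserve. In Section~\ref{sec:expectation}
we show that the generating series of the characters is a positive functional
on this cone. Section~\ref{sec:jack} describes the Jack limit, and
Section~\ref{sec:conclusion} completes the proofs.

\section{The main result: positivity of Kerov polynomials for Macdonald characters}
\label{sec:main}

By Lemma~\ref{lem:ch-nabla} below, $\Ch_\pi(\lambda)$ is the value at
$X_\lambda$ of an explicit element of $\Lambda$. We identify $\Ch_\pi$ with this
element. Let
\[ \Pos=\N[u,\hbar,R_1,R_2,\dots]\subset\Lambda. \]

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $k\geq1$ we have $\Ch_k-r_k\in\Pos$.
\item For every partition $\pi$ with $m\geq2$ parts we have
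$(-1)^{m-1}\kappa_\pi\in\hbar^{m-1}\,\Pos$.
\end{enumerate}
\end{thm}

By \eqref{eq:r}, each $R_j$ is a polynomial in $r_1,r_2,\dots$ with non-negative
rational coefficients. So the theorem has a form with a single family of
variables.

\begin{corollary}\label{cor:r}
For every non-empty partition $\pi$, the cumulant $(-1)^{\ell(\pi)-1}\kappa_\pi$
is a polynomial in $u,\hbar,r_1,r_2,\dots$ with non-negative rational
coefficients.
\end{corollary}

Let $\kappa^{(\alpha)}_\pi$ be defined from the Jack characters as in
\eqref{eq:cumulants}. Letting $q,t\to1$ we get the positivity conjectured by
Lassalle \cite{Las09}, in the normalization of \cite{DF16}. Its case $\gamma=0$
is the positivity theorem of F\'eray.

\begin{corollary}\label{cor:jack}
For every non-empty partition $\pi$, the cumulant
$(-1)^{\ell(\pi)-1}\kappa^{(\alpha)}_\pi$ is a polynomial in
$\gamma,R^{(\alpha)}_2,R^{(\alpha)}_3,\dots$ with non-negative coefficients. In
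particular, so is $\Ch^{(\alpha)}_k$.
\end{corollary}

The theorem can also be read without Young diagrams. At $q=t=1$ the operator
$\nabla$ becomes the algebra homomorphism of Lagrange inversion
\cite{GH96,BGHT99}, which in our notation is $h_k\mapsto R_k$. Part (a) says
that $\nabla p_k-(\nabla p_k)|_{q=t=1}\in\Pos$. The same method gives a
statement about the complete symmetric functions.

\begin{thm}\label{thm:h}
For every $k\geq1$ we have $(qt)^{1-k}\,\nabla h_k\in\Pos$.
\end{thm}

\section{The operator $\nabla$ and its extension}
\label{sec:nabla}

\subsection{What we use about Macdonald polynomials}

In this section $\Ht_\lambda=\Ht_\lambda[X;q,t]$. The \emph{weight} of the box
$\square=(i,j)$ is $\chi_\square=q^{j-1}t^{i-1}$. Let $B_\lambda$ be the sum and
$T_\lambda$ the product of the weights of the boxes of $\lambda$. The operator
$\nabla$ is defined by $\nabla\Ht_\lambda=T_\lambda\Ht_\lambda$, and the
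operators $D_n$ on $\Lambda$ by
\[ D(v)f=\sum_{n\in\mathbb Z}v^nD_nf=\Omega[-vX]\,f[X+M/v]. \]
We need the following facts; see \cite{GHT99,BGHT99} and
\cite[Chapter~VI]{Mac95}.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $D_0\Ht_\lambda=(1-MB_\lambda)\Ht_\lambda$.
\item\label{M2} $e_1\Ht_\lambda=\sum_\square d_\square\Ht_{\lambda+\square}$, where
the sum runs over the addable boxes and all $d_\square\neq0$.
\item\label{M3} $\Ht_\lambda[X;q^{-1},t^{-1}]=T_\lambda^{-1}\,\omega\Ht_\lambda$, where
$\omega p_k=(-1)^{k-1}p_k$.
\item\label{M4} (\cite[Theorem~I.1]{GHT99}.) For all $\pi$ and $\lambda$,
\[
(-1)^{|\pi|-\ell(\pi)}z_\pi\,p_\pi[M]\cdot[p_\pi]\Ht_\lambda[X+1]
=\Big(\nabla^{-1}\prod_i\big(p_{\pi_i}-(-1)^{\pi_i}\big)\Big)[MB_\lambda-1].
\]
\end{enumerate}

\begin{lem}\label{lem:ch-nabla}
$\Ch_\pi(\lambda)=\Big(\nabla\prod_i\big(p_{\pi_i}+(-1)^{\pi_i}\big)\Big)[X_\lambda]$.
\end{lem}

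\begin{proof}
Invert $q$ and $t$ in \ref{M4}. The left-hand side becomes
$(-1)^{\ell(\pi)}\Ch_\pi(\lambda)$, and the alphabet $MB_\lambda-1$ becomes
$-X_\lambda$. By \ref{M3}, the operator $\nabla^{-1}$ becomes
$\omega\nabla\omega$. For $f$ homogeneous of degree $n$ we have
$(\omega f)[-X]=(-1)^nf[X]$, and $\nabla$ preserves the degree. Hence
$(\omega\nabla\omega f)[-X]=(\nabla f^-)[X]$ for all $f$, where $f^-$ is obtained
from $f$ by $p_k\mapsto-p_k$. This gives the claim.
\end{proof}

\subsection{Operators on $\Lambda[y]$}

Let $V=\Lambda[y]$, graded by $\deg y=1$. We regard $\Lambda$ as a subspace of
$V$, and write $\ev\colon V\to\Lambda$ for the substitution $y=0$. Let $\Y$ be
the multiplication by $y$. For $f\in\Lambda$ and $k\geq0$ put
\begin{align*}
\Z(y^kf)&=\sum_{c\geq0}(qt)^cy^c\,D_{k-c}f,&
\W(y^kf)&=D_{k+1}f,\\
\F(y^kf)&=y^kD_0f-M\sum_{a=1}^ky^a\,\Z(y^{k-a}f).
\end{align*}
The operators $\Z$ and $\F$ preserve the degree. We abbreviate $\T=\Y\Z$ and
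$\U=\Z\Y$. Directly from the definitions,
\begin{equation}\label{eq:relations}
\U=qt\,\T+\W,\qquad \W=\ev\U,\qquad \ev\F=D_0\ev,\qquad \F\Y=\Y(\F-M\Z).
\end{equation}

\begin{lem}\label{lem:commute}
The operators $\F$ and $\Z$ commute.
\end{lem}

\begin{proof}
Put $D_{a,b}=\sum_{i\geq0}(qt)^iD_{a+i}D_{b-i}$; the sum is finite on every
$f\in\Lambda$. The coefficients of $(qt)^cy^c$ in $\F\Z(y^kf)$ and in
$\Z\F(y^kf)$ are, respectively,
\[
\Big(D_0D_{k-c}-M\sum_{a=1}^cD_{a-c,\,k-a}\Big)f,\qquad
\Big(D_{k-c}D_0-M\sum_{a=1}^kD_{a-c,\,k-a}\Big)f .
\]
With $n=k-c$ we therefore have to show that
\begin{equation}\label{eq:commutator}
D_0D_n-D_nD_0+M\sum_{i=1}^nD_{i,n-i}=0,
\end{equation}
where $\sum_{i=1}^n$ stands for $-\sum_{i=n+1}^0$ if $n<0$.

Let $x=v_2/v_1$. We have $D(v_1)D(v_2)f=\Omega[-Mx]\,N$, where
\[ N=\Omega[-(v_1+v_2)X]\,f[X+M/v_1+M/v_2] \]
is symmetric in $v_1,v_2$. So $D_{n-b}D_bf$ is the constant term of
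$v_1^{-n}x^{-b}\,\Omega[-Mx]N$. For $D_{n-b,b}f$ there is an extra factor
$1/(1-qtx)$. The left-hand side of \eqref{eq:commutator}, applied to $f$, is thus
the constant term of
\[
v_1^{-n}(x^{-n}-1)\Big(1+\frac{Mx}{(1-x)(1-qtx)}\Big)\Omega[-Mx]\,N .
\]
The large bracket equals $\Omega[Mx]$. What remains is $(v_2^{-n}-v_1^{-n})N$,
whose constant term vanishes by symmetry.
\end{proof}

\begin{propos}\label{prop:extension}
The operator $\Z$ is invertible, and $\nabla$ extends to an operator on $V$ such
that
\[ \nabla\Z=\Z\nabla,\qquad \nabla\Y=\T\nabla,\qquad \nabla\W=\W\Z\nabla . \]
\end{propos}

\begin{proof}
Let $V_\lambda$ be the eigenspace of $\F$ in degree $|\lambda|$ for the
eigenvalue $1-MB_\lambda$. It is stable under $\Z$, and it contains
$\Ht_\lambda$ by \ref{M1}. From \eqref{eq:relations} and
Lemma~\ref{lem:commute} we get $D_0\W=\W(\F-M\Z)$. Hence on $V_\lambda$
\begin{equation}\label{eq:intertwine}
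\W\Z=M^{-1}(1-MB_\lambda-D_0)\,\W .
\end{equation}
The operator $M^{-1}(1-MB_\lambda-D_0)$ multiplies $\Ht_{\lambda+\square}$ by
$\chi_\square$. Since $D(v)e_1=(e_1+M/v)D(v)$, we have $MD_1=D_0e_1-e_1D_0$, and
\ref{M1}, \ref{M2} give
\[
\W\Z^j\Ht_\lambda=-\sum_\square d_\square\,\chi_\square^{j+1}\,\Ht_{\lambda+\square}
\qquad (j\geq0).
\]
The weights are distinct, so $\W(V_\lambda)$ contains every
$\Ht_{\lambda+\square}$. In particular $\dim V_\lambda$ is at least the number
of addable boxes of $\lambda$.

The number of pairs $(\lambda,\square)$ with $|\lambda|=n$ and $\square$ addable
equals the number of partitions of $n+1$ with a marked part size. Deleting one
part of this size shows that it is the number of partitions of size at most $n$,
which is the dimension of the degree $n$ part of $V$. The $B_\lambda$ are
distinct, so $V=\bigoplus V_\lambda$, and $\W$ maps $V_\lambda$ isomorphically
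onto the span of the $\Ht_{\lambda+\square}$.

Let $\psi\in V_\lambda$ be the preimage of $\Ht_{\lambda+\square}$. These
vectors form a basis of $V$. By \eqref{eq:intertwine},
$\Z\psi=\chi_\square\psi$, so $\Z$ is invertible. By the last relation in
\eqref{eq:relations}, $\Y\psi\in V_{\lambda+\square}$. Let $\nabla$ act on
$V_\lambda$ by the scalar $T_\lambda$. The three relations hold on each $\psi$,
because $T_{\lambda+\square}=\chi_\square T_\lambda$.
\end{proof}

\subsection{Two formulas}

Let $S$ be the auxiliary alphabet, on which the operators do not act, and put
\[ \Theta=\nabla\,\Omega[SX]. \]
This is a series in $p_1[S],p_2[S],\dots$ with coefficients in $\Lambda$ and
constant term $1$.

\begin{lem}\label{lem:shift}
$\displaystyle \Theta-\Theta[X-My]=\sum_{n\geq1}h_n[MS]\;\T^{n-1}\Y\,\Theta$.
\end{lem}

\begin{proof}
For $f\in\Lambda$, the coefficient of $(qt)^cy^c$ in $\Z(f[X-My])$ is
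\[ [v^{-c}]\,D(v)\big(f[X-M/v]\big)=[v^{-c}]\,\Omega[-vX]f. \]
This is $f$ for $c=0$ and zero for $c>0$. So $\Z^{-1}f=f[X-My]$. In particular
$\Z^{-1}\Omega[SX]=\Omega[-MSy]\,\Omega[SX]$, that is,
\[ \Omega[SX]=\sum_{n\geq0}h_n[MS]\,\Y^n\Z^{-1}\Omega[SX]. \]
Apply $\nabla$ and use $\nabla\Y^n\Z^{-1}=\T^n\Z^{-1}\nabla$.
\end{proof}

Let $\mathcal H(s)=\sum_{k\geq0}s^k\,\nabla h_k\nabla^{-1}$ and
$\mathcal P(s)=\sum_{k\geq1}s^k\,\nabla p_k\nabla^{-1}$, where $h_k$ and $p_k$
act on $\Lambda$ by multiplication.

\begin{lem}\label{lem:hp}
As operators on $\Lambda$,
\begin{align}
\label{eq:h}
\mathcal H(s)&=1-s\,\W(1-sqt\,\T)^{-1},\\
\label{eq:p}
\mathcal P(s)&=\ev\big(1-(1-s\U)^{-1}\big)(1-sqt\,\T)^{-1}.
\end{align}
\end{lem}

\begin{proof}
Define $\W'\colon V\to\Lambda$ by $\W'(y^cf)=(qt)^{-c}h_{c+1}f$. For $k\geq0$,
\[ \sum_{j\geq0}h_jD_{k+1-j}f=[v^{k+1}]\,f[X+M/v]=0, \]
which says that $\W'\Z=-\W$. Hence $h_kf=-(qt)^{k-1}\W\Z^{-1}\Y^{k-1}f$ for
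$k\geq1$. By Proposition~\ref{prop:extension},
$\nabla(h_kf)=-(qt)^{k-1}\W\T^{k-1}\nabla f$, which is \eqref{eq:h}.

Write $\mathcal G=(1-sqt\,\T)^{-1}$. Since $\U=qt\,\T+\W$, we have on $V$
\[ \W\mathcal G\,(1-s\U)=\W-s\,\W\mathcal G\W=\mathcal H(s)\W . \]
So $\mathcal H(s)^{-1}\W\mathcal G=\W(1-s\U)^{-1}$. By Newton's identity,
\[
\mathcal P(s)=\mathcal H(s)^{-1}\,s\mathcal H'(s)
=-s\,\mathcal H(s)^{-1}\W\mathcal G^2=-s\,\W(1-s\U)^{-1}\mathcal G .
\]
It remains to use $\W=\ev\U$.
\end{proof}

\section{The transposed operators and a positive cone}
\label{sec:dual}

\subsection{Test series}

Define commuting operators $\partial_n$ on $\Lambda$ by
$f[X+Mz]=\sum_{n\geq0}z^n\partial_nf$, so that $\partial_0=1$. Let
\[ \mathcal A=\Lambda[[v,\eta_1,\eta_2,\dots]],\qquad \deg v=1,\quad\deg\eta_n=n, \]
and put $\eta_0=1$. In $\mathcal A$ the elements of $\Lambda$ are scalars. We
pair $\mathcal A$ with $V$ by
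\[
\big\langle a\,v^c\eta_{n_1}\cdots\eta_{n_l},\,F\big\rangle
=a\cdot\partial_{n_1}\cdots\partial_{n_l}\,[y^c]F\qquad(a\in\Lambda,\ F\in V).
\]
Only the terms of degree at most $\deg F$ contribute, so this extends to all of
$\mathcal A$. Note that $\langle1,F\rangle=\ev F$.

Let $[c]=(q^c-t^c)/(q-t)$. We use the following $\Lambda$-linear operators on
$\mathcal A$. The first four are linear over $\Lambda[[\eta_1,\eta_2,\dots]]$ and
are given by
\[
\sigma v^c=(qt)^cv^c,\qquad \delta v^c=[c]\,v^c,\qquad
\B v^c=\sum_{n=0}^c\eta_nv^{c-n},\qquad \Y^*g=\frac{g-g|_{v=0}}{v}.
\]
The fifth, $\Gamma$, is the algebra homomorphism with
\[ \Gamma v=v,\qquad \Gamma\eta_n=\eta_n+\hbar\,\delta\B v^n . \]
The map $\sigma$ is also an algebra homomorphism, and $\B$ commutes with $\Y^*$.
We write $\varphi$ for $\varphi(w)=w/v$, so that $\Omega[-vX]=1/\varphi$. Put
\[ \Z^*g=\B\big(\varphi^{-1}\,\Gamma\sigma g\big),\qquad
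\T^*=\Z^*\Y^*,\qquad \U^*=\Y^*\Z^* . \]

\begin{lem}\label{lem:transpose}
We have $\langle g,\Y F\rangle=\langle\Y^*g,F\rangle$ and
$\langle g,\Z F\rangle=\langle\Z^*g,F\rangle$. Consequently $\T^*$ and $\U^*$
are transposes of $\T$ and $\U$.
\end{lem}

\begin{proof}
The claim about $\Y$ is clear. Since
$\Omega[-Mx]=1+\hbar\sum_{c\geq1}[c]x^c$, we have
\[
\partial_n\big(\Omega[-vX]f\big)
=\Omega[-vX]\Big(\partial_n+\hbar\sum_{c=1}^n[c]v^c\partial_{n-c}\Big)f .
\]
Thus moving $\Omega[-vX]$ to the left of a product of the $\partial_n$ amounts
to applying $\Gamma$. For $g=v^c\eta_{n_1}\cdots\eta_{n_l}$ it follows that
\[
\langle g,\Z(y^kf)\rangle
=[v^k]\;(qtv)^c\,\partial_{n_1}\cdots\partial_{n_l}
\Big(\Omega[-vX]\sum_{n\geq0}v^{-n}\partial_nf\Big)
\]
is obtained from $[v^k]\,\varphi^{-1}(\Gamma\sigma g)\sum_n v^{-n}\eta_n$ by
replacing each $\eta_n$ with $\partial_n$ and applying the result to $f$. This
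is $\langle\Z^*g,y^kf\rangle$, because $k\geq 0$.
\end{proof}

\subsection{The cone}

For $j\geq1$ put
\[ \xi_j=(\B w^j)\big|_{v=0}=\sum_{n\geq j}\big([v^n]w^j\big)\,\eta_n . \]
Let $\Cone\subset\mathcal A$ be the set of power series in $w,\xi_1,\xi_2,\dots$
with coefficients in $\Pos$. It is closed under products and under formally
convergent sums, and it contains $\varphi$. The factor $\varphi$ in the
following two lemmas will be as important as the positivity itself.

\begin{lem}\label{lem:dilation}
Let $a$ be a variable and let $\tilde w$ be the series $w$ with $v$ replaced by
$(1+a)v$. Then
\[
\tilde w=w(1+a\varphi\,b_1)=(1+a)\,w\,b_2
\qquad\text{for some } b_1,b_2\in\N[a,R_1,R_2,\dots][[w]].
\]
\end{lem}

\begin{proof}
Write $\tilde w=w(1+\varphi b)$ and let $\varphi_n=\sum_j\binom jnR_jw^j$ for
$n\geq1$. By \eqref{eq:w} and Taylor's formula,
\begin{equation}\label{eq:taylor}
1+\varphi b=(1+a)\frac{\varphi(\tilde w)}{\varphi(w)}
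=(1+a)\Big(1+\sum_{n\geq1}\varphi_n\varphi^{n-1}b^n\Big).
\end{equation}
As $\varphi-\varphi_1=1-\sum_j(j-1)R_jw^j$, this can be written as
\[
b=\frac{a+a\varphi_1b+(1+a)\sum_{n\geq2}\varphi_n\varphi^{n-1}b^n}{1-\sum_j(j-1)R_jw^j}.
\]
All $\varphi_n$ are divisible by $w$. By induction on the power of $w$, the
coefficients of $b$ lie in $a\,\N[a,R_1,R_2,\dots]$. Take $b_1=b/a$, and let
$b_2$ be the last bracket in \eqref{eq:taylor}.
\end{proof}

\begin{lem}\label{lem:three}
For $g\in\Cone$, each of $\sigma g-g$, \ $\delta g$, \ $\B g-g$ and $\Gamma g-g$
belongs to $\varphi\,\Cone$.
\end{lem}

\begin{proof}
The operators $\sigma,\delta,\B$ are linear over the series in the $\xi_j$, so
for them it is enough to take $g=w^j$. The case $j=0$ is trivial. By
Lemma~\ref{lem:dilation},
\[ \tilde w^j=w^j+\varphi\sum_{n\geq1}a^ng_n,\qquad g_n\in\N[R_1,R_2,\dots][[w]]. \]
Setting $a=u$ gives the claim for $\sigma$.

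Next, $\delta w^j$ is the divided difference of $\tilde w^j$ between $a=q-1$ and
$a=t-1$. So $\delta w^j=\varphi\sum_n c_ng_n$ with
$c_n=\big((q-1)^n-(t-1)^n\big)/(q-t)$. Since $q+t-2=u+\hbar$,
\begin{equation}\label{eq:cn}
\sum_{n\geq1}c_nx^{n-1}=\frac1{1-(u+\hbar)x-\hbar x^2},
\end{equation}
and hence $c_n\in\N[u,\hbar]$. This gives the claim for $\delta$.

For $\B$, let $v_1$ be a second variable and let $w_1$ be the series $w$ in this
variable. Then $\B w^j-w^j$ is obtained from $v_1(w^j-w_1^j)/(v-v_1)$ by the
substitution $v_1^n\mapsto\eta_n$, which sends $w_1^i$ to $\xi_i$. From
$1/v=1/w+\sum_iR_iw^{i-1}$ we get
\[
\frac1{v_1}-\frac1v=\frac{w-w_1}{ww_1}\,(1-\rho),\qquad
\rho=\sum_{i,l\geq1}R_{i+l}\,w^iw_1^l .
\]
Therefore
\[
v_1\,\frac{w^j-w_1^j}{v-v_1}
=\varphi\cdot\frac{w_1}{1-\rho}\cdot\frac{w^j-w_1^j}{w-w_1},
\]
and the last two factors have coefficients in $\Pos$.

Finally, $\Gamma$ is an algebra homomorphism with $\Gamma w=w$ and
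$\Gamma\xi_j=\xi_j+\hbar\,\delta\B w^j$. The last term lies in $\varphi\,\Cone$ by
what we have just proved.
\end{proof}

\begin{propos}\label{prop:cone}
For every $g\in\Cone$,
\[
\Y^*g\in\varphi\,\Cone,\qquad \T^*g\in\Cone,\qquad
\U^*(\varphi g)\in\varphi\,\Cone,\qquad qt\,\T^*(wg)-g\in\varphi\,\Cone .
\]
\end{propos}

\begin{proof}
The operators $\Y^*$ and $\T^*$ vanish on series that do not involve $w$. Also
$\Y^*(wg)=\varphi g$, which gives the first claim. Next,
\[
\T^*(wg)=\B\Big(\frac{\sigma\varphi}{\varphi}\;\Gamma\sigma g\Big),
\qquad \frac{\sigma\varphi}{\varphi}=\frac{\sigma w}{qt\,w}.
\]
By Lemma~\ref{lem:dilation} with $a=u$, the series $\sigma w/(qt\,w)$ lies in
$\Cone$, and $\sigma w/w$ lies in $1+\varphi\,\Cone$. The second and the fourth
claims now follow from Lemma~\ref{lem:three}. The third follows from
$\U^*(\varphi g)=\U^*\Y^*(wg)=\Y^*\T^*(wg)$.
\end{proof}

\section{A positive functional}
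\label{sec:expectation}

\subsection{The functional $\EE$}

For $g\in\mathcal A$ put
\[ \EE(g)=\langle g,\Theta\rangle/\Theta . \]
This functional is $\Lambda$-linear, with $\EE(1)=1$. Since $\Theta$ does not
involve $y$, we have $\EE(wg)=0$. Let $\Pos_S$ be the set of power series in
$h_1[MS],h_2[MS],\dots$ with coefficients in $\Pos$.

\begin{propos}\label{prop:E}
$\EE(\Cone)\subset\Pos_S$.
\end{propos}

\begin{proof}
Let $g$ be a monomial in $\xi_1,\xi_2,\dots$ and let $j\geq1$. We pair
$g\,\B w^j$ with the identity of Lemma~\ref{lem:shift}. For $c\geq1$ and
$f\in\Lambda$,
\[
\sum_{n=0}^c\partial_n\,[y^{c-n}]f[X-My]=[y^c]\,f[X+My-My]=0 .
\]
Hence $\langle g\,\B w^j,\Theta[X-My]\rangle=0$. Moreover
$\langle g\,\B w^j,\Theta\rangle=\langle g\,\xi_j,\Theta\rangle$. By
Lemma~\ref{lem:transpose} we obtain
\begin{equation}\label{eq:recursion}
\EE(g\,\xi_j)=\sum_{n\geq1}h_n[MS]\;\EE\big(\Y^*(\T^*)^{n-1}(g\,\B w^j)\big).
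\end{equation}
The arguments of $\EE$ on the right-hand side lie in $\Cone$, by
Lemma~\ref{lem:three} and Proposition~\ref{prop:cone}.

We show by induction on $d$ that for each element of $\Cone$, the part of degree
$d$ in $S$ of its image lies in $\Pos_S$. This part depends only on the
monomials in $w,\xi_1,\xi_2,\dots$ of degree at most $d$, so it is enough to
consider one monomial. The monomial $1$ and the monomials divisible by $w$ are
clear. To any other monomial \eqref{eq:recursion} applies, and its right-hand
side involves only parts of degree smaller than $d$.
\end{proof}

\subsection{The functional $\EE_s$}

We extend all operators linearly to power series in $s$, and put
\[ \EE_s=\EE\circ(1-sqt\,\T^*)^{-1},\qquad
\Delta=\frac{\varphi(w)-\varphi(s)}{w-s}\in\Cone[[s]] . \]
As before, $\varphi$ without an argument means $\varphi(w)$. By
Propositions~\ref{prop:cone} and~\ref{prop:E},
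\begin{equation}\label{eq:Es-positive}
\EE_s\big(\Cone[[s]]\big)\subset\Pos_S[[s]].
\end{equation}
Also $\EE_s(1)=1$, because $\T^*1=0$. The next lemma says that $\EE_s$ replaces
$w$ by $s$, up to positive corrections that are divisible by $\varphi(s)$.

\begin{lem}\label{lem:Es}
For every $g\in\Cone[[s]]$, both $\EE_s(\varphi g)$ and $\EE_s\big((w-s)g\big)$
belong to $\varphi(s)\,\Pos_S[[s]]$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:cone} we have $qt\,\T^*(wg)=g+\varphi g'$ with
$g'\in\Cone[[s]]$. Since $\EE_s=\EE+s\,\EE_s\circ qt\,\T^*$ and $\EE(wg)=0$,
\begin{equation}\label{eq:w-s}
\EE_s\big((w-s)g\big)=s\,\EE_s(\varphi g').
\end{equation}
So the second claim follows from the first. Now write
$\varphi=\varphi(s)+(w-s)\Delta$ and apply \eqref{eq:w-s} to $\Delta g$. This
gives
\[ \EE_s(\varphi g)=\varphi(s)\,\EE_s(g)+s\,\EE_s(\varphi g_1) \]
for some $g_1\in\Cone[[s]]$. Iterating,
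$\EE_s(\varphi g)=\varphi(s)\,\EE_s(g+sg_1+s^2g_2+\cdots)$ with all
$g_i\in\Cone[[s]]$, and \eqref{eq:Es-positive} applies.
\end{proof}

\subsection{The generating series of the characters}

\begin{propos}\label{prop:key}
$\displaystyle\frac{\mathcal P(s)\Theta}{\Theta}-\frac{s\varphi'(s)}{\varphi(s)}\in\Pos_S[[s]]$.
\end{propos}

\begin{proof}
By \eqref{eq:p} and Lemma~\ref{lem:transpose},
\begin{equation}\label{eq:P-dual}
\frac{\mathcal P(s)\Theta}{\Theta}=\EE_s\big(1-(1-s\U^*)^{-1}1\big).
\end{equation}
The operator $\U^*$ does not preserve $\Cone$. We get around this by finding an
approximate value of $(1-s\U^*)^{-1}1$ whose error lies in the smaller cone
$\varphi\,\Cone[[s]]$, which $\U^*$ does preserve.

Let $b=\varphi(s)-s\Delta$. Then $b=\varphi-w\Delta$, so
$\varphi^{-1}b=1-v\Delta$. By Lemma~\ref{lem:three},
$\sigma\Delta=\Delta+\varphi g_0$ with $g_0\in\Cone[[s]]$. As $b$ does not
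involve the $\eta_n$,
\[ \varphi^{-1}\,\Gamma\sigma b=1-v\Delta-sg_0 . \]
Since $\B$ commutes with $\Y^*$, it follows that $\U^*b=-\B\Delta-s\,\Y^*\B g_0$,
and so
\[
(1-s\U^*)\,b=\varphi(s)+s(\B\Delta-\Delta)+s^2\,\Y^*\B g_0 .
\]
The last two terms lie in $\varphi\,\Cone[[s]]$, by Lemma~\ref{lem:three} and
Proposition~\ref{prop:cone}. Apply $(1-s\U^*)^{-1}$, which preserves
$\varphi\,\Cone[[s]]$ by Proposition~\ref{prop:cone}. We get
$b=\varphi(s)(1-s\U^*)^{-1}1+\varphi g_1$ with $g_1\in\Cone[[s]]$, that is,
\[ 1-(1-s\U^*)^{-1}1=\frac{s\Delta+\varphi g_1}{\varphi(s)} . \]
Finally, $\Delta=\varphi'(s)+(w-s)g_2$ with $g_2\in\Cone[[s]]$, because $\Delta$
is a series in $w$ and $s$ with coefficients in $\Pos$. So \eqref{eq:P-dual}
equals
\[
\frac{s\varphi'(s)}{\varphi(s)}
+\frac{s\,\EE_s\big((w-s)g_2\big)+\EE_s(\varphi g_1)}{\varphi(s)},
\]
and Lemma~\ref{lem:Es} completes the proof.
\end{proof}

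\section{The Jack limit}
\label{sec:jack}

Fix $\alpha>0$ and put $A=\sqrt\alpha$. For a Young diagram $\lambda$, let $c$
run over the numbers $A(j-1)-(i-1)/A$ for the addable boxes $(i,j)$, and $c'$
over the numbers $Aj-i/A$ for the removable boxes. The free cumulants that
appear in \eqref{eq:jack-example} are
\[
R^{(\alpha)}_{k+1}(\lambda)=-\frac1k\,[\zeta^{-1}]
\Big(\frac{\prod(\zeta-c)}{\prod(\zeta-c')}\Big)^{k},
\]
where we expand at $\zeta=\infty$. For fixed $\alpha$, the functions
$R^{(\alpha)}_2,R^{(\alpha)}_3,\dots$ on the set of Young diagrams are
algebraically independent \cite{Las09,DF16}.

\begin{lem}\label{lem:limit}
Let $q=e^{-\varepsilon A}$ and $t=e^{\varepsilon/A}$. For fixed $\lambda$ and
$\varepsilon\to0$,
\begin{gather*}
\varepsilon^{-1}u\to\gamma,\qquad \varepsilon^{-2}\hbar\to1,\qquad
\varepsilon^{-k-1}r_k[X_\lambda]\to k\,R^{(\alpha)}_{k+1}(\lambda),\\
\varepsilon^{-|\pi|-\ell(\pi)}\Ch_\pi(\lambda)\to
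\Big(\prod_i\pi_i\Big)\Ch^{(\alpha)}_\pi(\lambda).
\end{gather*}
\end{lem}

\begin{proof}
The first two limits are clear. From \eqref{eq:r} and $\varphi=w/v$,
\[
r_k-(-1)^k=\Res\,w^{-k}\,d\log\varphi=-\Res\,w^{-k}\,\frac{dv}v .
\]
At $X=X_\lambda$, the right-hand side is minus the sum of all finite residues of
$G_\lambda(z)^{-k}dz/z$. Since $\prod x=\prod x'$, we have $G_\lambda(0)=-1$, so
the residue at $0$ is $(-1)^k$. Therefore
\[ r_k[X_\lambda]=-\frac1{2\pi i}\oint G_\lambda(z)^{-k}\,\frac{dz}z, \]
where the contour surrounds the points $x'$ and not $0$. We have
$x=e^{\varepsilon c}$ and $x'=e^{\varepsilon c'}$. The substitution
$z=e^{\varepsilon\zeta}$, with $\zeta$ on a fixed large circle, gives the third
limit.

Let $n=|\lambda|$, and let $J_\lambda$ be the integral form of the Macdonald
polynomial. Then $J_\lambda[X;q^{-1},t]$ is a power of $t$ times
$\Ht_\lambda[X(1-t);q^{-1},t^{-1}]$. As $q^{-1}=t^\alpha$, we have
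$(1-t)^{-n}J_\lambda[X;q^{-1},t]\to J^{(\alpha)}_\lambda$
\cite[Section~VI.10]{Mac95}. Hence, for $|\rho|=n$,
\[
[p_\rho]\Ht_\lambda[X;q^{-1},t^{-1}]
=\Big(-\frac\varepsilon A\Big)^{n-\ell(\rho)}\,
\frac{[p_\rho]J^{(\alpha)}_\lambda+o(1)}{\prod_i\rho_i}.
\]
After the shift $X\mapsto X+1$, the partitions $\rho$ that contribute to the
coefficient of $p_\pi$ are those obtained from $\pi$ by adding parts. For them
$n-\ell(\rho)\geq|\pi|-\ell(\pi)$, with equality exactly when all the added
parts are equal to $1$. So
\begin{multline*}
[p_\pi]\Ht_\lambda[X+1;q^{-1},t^{-1}]\\
=\Big(-\frac\varepsilon A\Big)^{|\pi|-\ell(\pi)}\,
\frac{[p_\pi]J^{(\alpha)}_\lambda(p_1+1,p_2,\dots)+o(1)}{\prod_i\pi_i}.
\end{multline*}
Insert this in \eqref{eq:def-ch} and use
$(1-q^{-k})(1-t^{-k})\sim-k^2\varepsilon^2$.
\end{proof}

\section{Conclusion. Proofs of the main results}
\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
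By Lemma~\ref{lem:ch-nabla},
\[
\sum_\pi\Ch_\pi\frac{p_\pi[S]}{z_\pi}
=\Theta\cdot\exp\sum_{k\geq1}(-1)^k\frac{p_k[S]}k .
\]
Take the logarithm and apply $k\,\partial/\partial p_k[S]$. This operator sends
$\Theta$ to $\nabla(p_k\,\Omega[SX])=[s^k]\mathcal P(s)\Theta$, so
\[
\sum_\mu\kappa_{(k)\cup\mu}\frac{p_\mu[S]}{z_\mu}
=[s^k]\,\frac{\mathcal P(s)\Theta}\Theta+(-1)^k .
\]
By \eqref{eq:r} we have $r_k=[s^k]\,s\varphi'(s)/\varphi(s)+(-1)^k$.
Proposition~\ref{prop:key} therefore gives
\[
\sum_\mu\kappa_{(k)\cup\mu}\frac{p_\mu[S]}{z_\mu}
=r_k+\sum_\nu a_{k,\nu}\,h_\nu[MS]\qquad\text{with all } a_{k,\nu}\in\Pos .
\]
The term $\mu=\emptyset$ is part (a).

For part (b), write $h_\nu=\sum_\mu L_{\nu\mu}\,p_\mu/z_\mu$. The numbers
$L_{\nu\mu}$ are values of a permutation character, so they lie in $\N$. For
$\mu\neq\emptyset$ we get
\[ \kappa_{(k)\cup\mu}=p_\mu[M]\sum_\nu L_{\nu\mu}\,a_{k,\nu}. \]
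It remains to check that $-p_l[M]\in\hbar\,\N[u,\hbar]$ for each $l\geq1$. Indeed,
\[
-p_l[M]=\hbar\sum_{0\leq i,j<l}q^it^j
=\hbar\Big(\sum_{c=1}^l[c]+\sum_{j=1}^{l-1}(1+u)^j\,[l-j]\Big),
\]
and $[c]=\sum_{n\geq1}\binom cnc_n\in\N[u,\hbar]$ by \eqref{eq:cn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
By \eqref{eq:h}, we have $(qt)^{1-k}\nabla h_k=-\ev\U\T^{k-1}1$. This is the
value at $S=0$ of $\EE\big((\T^*)^{k-1}(-\U^*1)\big)$. Now
\[ -\U^*1=-\B\Y^*(\varphi^{-1})=\B\Big(\frac{\varphi-1}w\Big)\in\Cone, \]
so Propositions~\ref{prop:cone} and~\ref{prop:E} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jack}]
Let $K(u,\hbar,r_1,r_2,\dots)$ be the polynomial from Corollary~\ref{cor:r}, and
let $d=|\pi|+\ell(\pi)$. Give $u$, $\hbar$ and $r_k$ the weights $1$, $2$ and
$k+1$. Let $K_0$ be the non-zero homogeneous part of $K$ of the lowest weight
$d_0$; if $K=0$, the Jack cumulant vanishes by Lemma~\ref{lem:limit}. By the same
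lemma, for all $\alpha$ and $\lambda$,
\begin{align*}
\varepsilon^{-d_0}K&\to K_0\big(\gamma,1,R^{(\alpha)}_2,2R^{(\alpha)}_3,3R^{(\alpha)}_4,\dots\big),\\
\varepsilon^{-d}K&\to(-1)^{\ell(\pi)-1}\Big(\prod_i\pi_i\Big)\kappa^{(\alpha)}_\pi .
\end{align*}
The first limit is not identically zero, because $\gamma$ takes all real values
and the free cumulants are algebraically independent. Since the second limit
is finite, $d_0\geq d$. So the second limit is either zero or equal to the first
one, which has non-negative coefficients.
\end{proof}

\end{document}
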